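\documentclass[12pt,a4paper]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\newtheorem{lblclaim}{Claim}
\newtheorem*{adef}{Definition}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\defect}{def}
\newcommand{\Ind}{\textsc{Induced}}

\begin{document}

\title{Every induced pattern is as hard to detect as a clique of linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deciding whether an $n$-vertex graph contains a fixed $k$-vertex graph $H$ as an induced subgraph is never harder than finding a $k$-clique. It has been an open problem whether it can be substantially easier: the known reductions from clique detection that apply to every pattern reach cliques of order at most about $\sqrt{k}$. We show that, for every $H$, the problem is at least as hard as detecting a clique on $\Omega(k)$ vertices, by a reduction which multiplies the number of vertices by $k$. Hence all $k$-vertex patterns have the same running-time exponent, up to an absolute constant factor. In particular, every pattern requires time $n^{\Omega(k)}$ under the Exponential Time Hypothesis and, unconditionally, bounded-depth circuits of size $n^{\Omega(k)}$. The proof adapts a method, based on minimal elements and graph minors, that was developed for multicolour subgraph problems; an extremal choice takes the place of the colours.
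\end{abstract}

\section{Introduction}

The detection of a small pattern in a large graph is among the basic problems of parameterised and fine-grained complexity. This paper concerns the induced version, in which both the edges and the non-edges of the pattern must be reproduced. Every graph $H$ gives rise to one such problem:

\begin{quote}
$\Ind(H)$\\
\textit{Input:} An $n$-vertex graph $G$.\\
\textit{Question:} Does $G$ have an induced subgraph isomorphic to $H$?
\end{quote}

If $H$ has $k$ vertices then exhaustive search takes time $O(n^k)$, and Ne\v{s}et\v{r}il and Poljak \cite{np85} showed that the problem is no harder than detecting a $k$-clique. Floderus, Kowaluk, Lingas and Lundell \cite{fkll15} asked whether some patterns are substantially easier than others, and gave evidence that none is. In quantitative form, the question is whether every $k$-vertex pattern is as hard to detect as a clique on $\Omega(k)$ vertices.

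Two lines of work have given partial answers. Reductions from clique detection that apply to all patterns were found in \cite{dvv19,dv22}, but they do not go beyond cliques of order $\sqrt{k}$. A lower bound of $n^{\Omega(k)}$ for all patterns was proved in \cite{mrs21}, but it rests on a strong average-case assumption about planted cliques. To the best of our knowledge, no such bound was known under the Exponential Time Hypothesis (ETH). Section \ref{existing} gives more detail.

We answer the question affirmatively. For every sufficiently large $k$ and every $k$-vertex graph $H$, we prove that:
\begin{enumerate}
\item detecting a clique on $\lfloor k/2000 \rfloor$ vertices in an $n$-vertex graph reduces to solving $\Ind(H)$ on one graph with $kn$ vertices (Theorem \ref{main});
\item the optimal running-time exponent of $\Ind(H)$ is within a factor $2001$ of that of $k$-clique detection (Corollary \ref{exponents});
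\item assuming ETH, $\Ind(H)$ requires time $n^{\Omega(k)}$ (Corollary \ref{eth}); and
\item bounded-depth circuits for $\Ind(H)$ require size $n^{\Omega(k)}$ (Corollary \ref{circuits}).
\end{enumerate}
The first, second and fourth results need no hypothesis, and all four are optimal up to the constant factors, which we have not tried to optimise.

Our starting point is a construction of Meeks \cite{meeks16} for multicolour subgraph problems. It encodes cliques along a large minor of a graph that is \emph{minimal} with some property, and uses minimality to show that a solution cannot violate any part of the encoding. We apply this idea to a family of maps from $H$ to a set of colours, and obtain a reduction whose output needs no colours.

Section \ref{prelim} fixes notation and the complexity background. In Section \ref{landscape} we review earlier results and the methods behind them. Section \ref{new} contains the reduction and its consequences, and Section \ref{future} lists some remaining questions.

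\section{Preliminaries}
\label{prelim}

\subsection{Notation and Definitions}

\subsubsection*{Graphs and embeddings}

Graphs are finite, undirected and simple, and $K_t$ is the complete graph on $t$ vertices. For distinct vertices $u,v$ of a graph $G$ we put $G(u,v)=1$ if $uv \in E(G)$, and $G(u,v)=0$ otherwise. A \emph{strong embedding} of $H$ in $G$ is an injective map $\theta: V(H) \to V(G)$ with $G(\theta(u),\theta(v)) = H(u,v)$ for all distinct $u,v$. Thus $G$ is a yes-instance of $\Ind(H)$ exactly when such a map exists.

A \emph{fibre} of a map is the preimage of a single element. The parts of a partition are allowed to be empty.

\subsubsection*{Minors}

A graph $Q$ has a \emph{$K_t$-minor} if there are disjoint non-empty sets $S_1,\ldots,S_t \subseteq V(Q)$, the \emph{branch sets}, such that each induces a connected subgraph and every two are joined by an edge.

\subsection{Exponents and Lower Bounds}

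We write $e(H)$ for the infimum of all real numbers $c \geq 2$ such that $\Ind(H)$ can be solved in time $O(n^c)$. The pattern is fixed here, so the implied constant may depend on $H$. The restriction $c \geq 2$ allows time to read or write an adjacency matrix.

A \emph{projection} is a transformation of graphs in which each entry of the output adjacency matrix is a constant, a fixed entry of the input adjacency matrix, or the negation of such an entry. Which of these it is may depend on the number of input vertices, but not otherwise on the input.

ETH asserts that, for some $\delta>0$, 3-SAT on $N$ variables cannot be solved in time $O(2^{\delta N})$. We use the following two published results.

\begin{thm}[\cite{ipz01}]
\label{ipz}
Assuming ETH, there is $\delta>0$ such that 3-colourability of $N$-vertex graphs cannot be decided in time $O(2^{\delta N})$.
\end{thm}

\begin{thm}[\cite{rossman08}]
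\label{rossman}
For every sufficiently large fixed $t$, no family of bounded-depth circuits of size $O(n^{t/4})$, with negations and unbounded fan-in AND and OR gates, decides whether an $n$-vertex graph contains $K_t$.
\end{thm}

\section{The Complexity Landscape}
\label{landscape}

\subsection{Existing results}
\label{existing}

Some patterns are known to admit faster algorithms than the best we have for the clique of the same order. An induced four-vertex path can be found in linear time \cite{cps85}, and every four-vertex pattern other than the clique and the independent set can be detected, with randomisation, in essentially the time known for triangles \cite{vwwy15}. Some loss in the order of the clique is therefore to be expected in any general lower bound.

Chen, Thurley and Weyer \cite{ctw08} proved that induced subgraph detection is W[1]-hard on every infinite recursively enumerable class of patterns. For \emph{counting} induced copies, every $k$-vertex pattern is as hard as $K_k$ (see \cite{cdm17}). The counting argument relies on cancellation, and does not apply to detection.

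For detection, Floderus et al.\ \cite{fkll15} obtained reductions from cliques of linear size for particular families, including paths and cycles. Dalirrooyfard, Vuong and Vassilevska Williams \cite{dvv19} showed that $H$ is at least as hard as its largest clique and, if Hadwiger's conjecture holds, at least as hard as the clique of order $\chi(H)$. One may replace $H$ by its complement $\overline{H}$, and $\chi(H)\chi(\overline{H}) \geq k$, so this gives a conditional reduction from cliques of order $\sqrt{k}$. For random patterns they reached order $k/\log k$ unconditionally. Dalirrooyfard and Vassilevska Williams \cite{dv22} removed Hadwiger's conjecture from the general bound, at some cost in the order of the clique, and showed that a core is as hard as its largest clique minor.

Manurangsi, Rubinstein and Schramm \cite{mrs21} proved that every pattern requires time $n^{\Omega(k)}$ under their Strongish Planted Clique Hypothesis. Their argument needs instances in which the no-case has no dense $k$-vertex subgraph, and the average-case hypothesis supplies these.

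\subsection{Methods}
\label{methods}

\subsubsection{Minors and minimal elements}

The encoding of cliques along a minor goes back to Grohe, Schwentick and Segoufin \cite{gss01} and to Grohe \cite{grohe07}. Each vertex of the pattern is replaced by a class of candidates, and candidates in adjacent classes are joined when the data they carry are consistent. A copy of the pattern with one vertex in each class then describes a clique.

Meeks \cite{meeks16} extended this to properties satisfied by many graphs. The construction is applied to a graph $H$ that is minimal with the property. A set with one vertex in each class induces a subgraph of $H$, and every inconsistency deletes an edge, so by minimality the set has the property only if there is no inconsistency. For decision problems the argument requires the multicolour setting, where taking one vertex from each class is part of the problem statement.

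\subsubsection{Cores and chromatic number}

Without colours, a copy of $H$ may use some classes repeatedly and omit others. The reductions of \cite{grohe07,dvv19,dv22} control such copies through homomorphisms: the constructed graph maps to the pattern, so a subgraph of the pattern that cannot be mapped to anything smaller must be used in full. The resulting bounds are limited by the order of the core of $H$ or of $\overline{H}$. If $H$ consists of $\sqrt{k}$ disjoint cliques of order $\sqrt{k}$, then both cores are $K_{\sqrt{k}}$.

To pass this limit we use edges and non-edges at the same time. The minor that carries our encoding is not a minor of $H$; it lies in an auxiliary graph which records where we can afford to reverse adjacencies.

\subsection{Relationships between patterns}

The next two facts are standard. We include their short proofs since we need the versions for a fixed pattern.

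\begin{prop}[see \cite{np85}]
\label{upper}
If $H$ has $k$ vertices and $1 \leq t \leq k$, then
$$e(H) \leq e(K_k) \leq \lceil k/t \rceil \, e(K_t).$$
\end{prop}
\begin{proof}
Given $G$, form a graph on $V(H) \times V(G)$ by joining $(u,a)$ and $(v,a')$ when $u \neq v$, $a \neq a'$ and $G(a,a')=H(u,v)$. Its $k$-cliques correspond to the strong embeddings of $H$ in $G$. This proves the first inequality.

For the second, write $k=k_1+\cdots+k_t$ with $1 \leq k_\ell \leq \lceil k/t \rceil$. Take a vertex $(\ell,C)$ for each $\ell$ and each $k_\ell$-clique $C$ of $G$. Join $(\ell,C)$ and $(\ell',C')$ when $\ell \neq \ell'$ and $C,C'$ are disjoint sets whose union is a clique. This graph has $O(n^{\lceil k/t \rceil})$ vertices, and contains $K_t$ exactly when $G$ contains $K_k$.
\end{proof}

\begin{prop}[see \cite{chkx06}]
\label{clique-eth}
Assuming ETH, there is $\gamma>0$ such that $e(K_t) \geq \gamma t$ for all $t$.
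\end{prop}
\begin{proof}
Split the vertices of an $N$-vertex graph into $t$ blocks of size at most $\lceil N/t \rceil$. Form a graph whose vertices are the proper 3-colourings of the individual blocks, two being adjacent when they colour different blocks and are together proper. It contains $K_t$ exactly when the original graph is 3-colourable. An $O(n^c)$ algorithm for $K_t$, with $c \geq 2$, therefore decides 3-colourability in time $3^{cN/t}N^{O(1)}$. By Theorem \ref{ipz}, we have $c \geq \delta t/\log_2 3$.
\end{proof}

\section{New results}
\label{new}

Throughout this section, $H$ is a graph with vertex set $V$, and $k=|V|$ exceeds a sufficiently large absolute constant. We set
$$b = \lceil k/256 \rceil \qquad \text{and} \qquad t = \lfloor k/2000 \rfloor.$$
Our aim is to turn any graph $G$ into a graph $G_H$ that contains an induced copy of $H$ if and only if $G$ contains $K_t$.

The vertices of $G_H$ will be divided into colour classes, which are either all independent sets or all cliques. A copy of $H$ in $G_H$ gives each vertex of $H$ a colour, and the maps from $V$ to the colours that arise in this way belong to a family that we call \emph{foldings}. We cannot make every folding injective. We show instead, in Section \ref{foldings}, that the family can be set up so that every folding uses linearly many colours from each of two sets $L$ and $R$, and behaves in a prescribed way on nearly all pairs in $L \times R$. In Section \ref{reduction} we build $G_H$ from an extremal folding. The complexity results follow in Section \ref{complexity-results}.

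\subsection{Foldings of the pattern}
\label{foldings}

\subsubsection{Choosing between independent sets and cliques}

Let $\tau \in \{0,1\}$, let $X \subseteq V$, and let $B$ be a graph. A \emph{$\tau$-collapse} of $X$ to $B$ is a map $\varphi: X \to V(B)$ such that, for all distinct $u,v \in X$,
$$
H(u,v) = \begin{cases}
\tau & \text{if } \varphi(u)=\varphi(v),\\
B(\varphi(u),\varphi(v)) & \text{otherwise.}
\end{cases}
$$
So a $0$-collapse identifies only non-adjacent twins of $H[X]$, and a $1$-collapse identifies only adjacent twins. Let $c_\tau(X)$ be the least number of vertices in a graph to which $X$ has a $\tau$-collapse. Clearly $c_\tau(X) \leq |X|$, and $c_\tau(W) \leq c_\tau(X)$ whenever $W \subseteq X$.

The first lemma expresses the familiar fact that no vertex has twins of both kinds.

\begin{lma}
\label{twins}
For every $X \subseteq V$, we have $c_0(X)+c_1(X) \geq |X|$.
\end{lma}
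\begin{proof}
Let $\varphi_0$ be a $0$-collapse and $\varphi_1$ a $1$-collapse of $X$. It suffices to show that each $u \in X$ is alone in its fibre under at least one of these maps.

Suppose instead that $\varphi_0(v)=\varphi_0(u)$ and $\varphi_1(w)=\varphi_1(u)$, with $v,w \neq u$. Then $H(u,v)=0$ and $H(u,w)=1$, so $v \neq w$. As $u$ and $w$ are adjacent we have $\varphi_0(w) \neq \varphi_0(u)$, and hence $H(v,w)=H(u,w)=1$. As $u$ and $v$ are non-adjacent we have $\varphi_1(v) \neq \varphi_1(u)$, and hence $H(v,w)=H(v,u)=0$. This is a contradiction.
\end{proof}

We need a version of this statement that survives cutting $H$ into a few pieces and ignoring the adjacencies between them.

\begin{adef}
For an integer $s \geq 0$, a \emph{$(\tau,s)$-partition} is a partition of $V$ into sets $X,Y_1,\ldots,Y_s$ such that
$$c_\tau(X) \leq \lceil k/2^s \rceil \qquad \text{and} \qquad c_\tau(Y_j) \leq b \quad \text{for } 1 \leq j \leq s.$$
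\end{adef}

\begin{lma}
\label{stuck}
There are $\tau \in \{0,1\}$ and $s \in \{0,\ldots,7\}$ such that a $(\tau,s)$-partition exists, but a $(\tau,s+1)$-partition does not.
\end{lma}
\begin{proof}
Taking $X=V$ gives both a $(0,0)$-partition and a $(1,0)$-partition. If the lemma fails, there is therefore both a $(0,8)$-partition and a $(1,8)$-partition. Each has nine parts. Every part of the first has $c_0 \leq b$, and every part of the second has $c_1 \leq b$.

Some part of the first meets some part of the second in a set $W$ with $|W| \geq k/81$. Lemma \ref{twins} now gives
$$\frac{k}{81} \leq c_0(W)+c_1(W) \leq 2b \leq \frac{k}{128}+2,$$
which is false for large $k$.
\end{proof}

From now on, fix $\tau$ and $s$ as in Lemma \ref{stuck}, together with a $(\tau,s)$-partition $X,Y_1,\ldots,Y_s$.

\subsubsection{Colours and foldings}

Choose $\tau$-collapses of $X,Y_1,\ldots,Y_s$ to vertex-disjoint graphs $B_0,B_1,\ldots,B_s$ respectively, each with as few vertices as possible. Let $B$ be the disjoint union of these graphs, let $P=V(B)$, and let $\varphi^*: V \to P$ be the union of the collapses. We call the elements of $P$ \emph{colours}; note that $|P| \leq k$.

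Split $V(B_0)$ as evenly as possible into sets $L$ and $R$, and put $P_j=V(B_j)$ for $1 \leq j \leq s$. Then
\begin{equation}
\label{sizes}
|L|,|R| \leq \lceil k/2^{s+1} \rceil \qquad \text{and} \qquad |P_j| \leq b \quad \text{for } 1 \leq j \leq s.
\end{equation}
We refer to $L,R,P_1,\ldots,P_s$ as the \emph{groups}. For an arbitrary map $\varphi: V \to P$, its set of \emph{mismatches} is
$$M(\varphi) = \{(i,j) \in L \times R : H(u,v) \neq B(i,j) \text{ for some } u \in \varphi^{-1}(i),\ v \in \varphi^{-1}(j)\}.$$
Since $\varphi^*$ restricts to a $\tau$-collapse of $X$ to $B_0$, we have $M(\varphi^*)=\emptyset$.

The next lemma says that forbidding mismatches on a sparse set of pairs prevents them almost everywhere. Its proof is the union bound known in learning theory as Occam's razor \cite{behw87}.

\begin{lma}
\label{sample}
There is a set $Z \subseteq L \times R$ with $|Z| \leq k^{3/2}$ such that every map $\varphi: V \to P$ with $M(\varphi) \cap Z = \emptyset$ satisfies $|M(\varphi)| \leq 2k^{3/2}\ln k$.
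\end{lma}
\begin{proof}
Put each pair of $L \times R$ into $Z$ independently with probability $k^{-1/2}$. As $|L||R| \leq k^2/4$, Markov's inequality shows that $|Z|>k^{3/2}$ with probability at most $1/4$.

If $|M(\varphi)|>2k^{3/2}\ln k$, then $Z$ avoids $M(\varphi)$ with probability
$$(1-k^{-1/2})^{|M(\varphi)|} \leq \exp(-2k\ln k) = k^{-2k}.$$
There are at most $k^k$ maps from $V$ to $P$, so the probability that this happens for any of them is at most $k^{-k} \leq 1/4$. Hence a suitable $Z$ exists.
\end{proof}

Fix such a set $Z$.

\begin{adef}
A \emph{folding} is a map $\varphi: V \to P$ satisfying the following conditions.
\begin{description}
\item[Condition 1:] If $u \neq v$ and $\varphi(u)=\varphi(v)$, then $H(u,v)=\tau$.
\item[Condition 2:] If $\varphi(u)$ and $\varphi(v)$ are distinct colours in the same group, then $H(u,v)=B(\varphi(u),\varphi(v))$.
\item[Condition 3:] $M(\varphi) \cap Z = \emptyset$.
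\end{description}
\end{adef}

The map $\varphi^*$ is a folding, so foldings exist. Our choice of $\tau$ and $s$ ensures that none of them can neglect $L$ or $R$.

\begin{lma}
\label{many-colours}
Every folding $\varphi$ satisfies $|\varphi(V) \cap L|>b$ and $|\varphi(V) \cap R|>b$.
\end{lma}
\begin{proof}
By Conditions 1 and 2, for each group $A$ the map $\varphi$ restricts to a $\tau$-collapse of $\varphi^{-1}(A)$ to $B[\varphi(V) \cap A]$. Thus $c_\tau(\varphi^{-1}(A)) \leq |\varphi(V) \cap A|$.

If $|\varphi(V) \cap L| \leq b$, it follows from \eqref{sizes} that
$$\varphi^{-1}(R),\ \varphi^{-1}(P_1),\ \ldots,\ \varphi^{-1}(P_s),\ \varphi^{-1}(L)$$
is a $(\tau,s+1)$-partition, contrary to the choice of $\tau$ and $s$. Exchanging $L$ and $R$ proves the other inequality.
\end{proof}

\subsection{Encoding cliques in an extremal folding}
\label{reduction}

\subsubsection{Construction}
\label{construction}

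We make two extremal choices. First, let $U \subseteq P$ be a smallest set which is the image of a folding. Put $U_L=U \cap L$ and $U_R=U \cap R$.

A \emph{transversal} of a folding $\psi$ with image $U$ is a map $\rho: U \to V$ such that $\psi(\rho(i))=i$ for all $i \in U$. We define
$$\cost(\rho) = |\{(i,j) \in U_L \times U_R : H(\rho(i),\rho(j)) \neq B(i,j)\}|,$$
and we let the \emph{defect} $\defect(\psi)$ be the \emph{minimum} cost of a transversal of $\psi$. For the second choice, fix a folding $\varphi$ whose defect is \emph{maximum} among all foldings with image $U$.

Let $Q$ be the bipartite graph with vertex classes $U_L$ and $U_R$ in which $i \in U_L$ and $j \in U_R$ are adjacent if and only if $(i,j) \notin Z \cup M(\varphi)$. This graph will carry the encoding.

\begin{lma}
\label{minor}
The graph $Q$ has a $K_t$-minor.
\end{lma}
\begin{proof}
By Lemma \ref{many-colours}, both vertex classes have more than $k/256$ vertices. By Lemma \ref{sample} and Condition 3, at most $3k^{3/2}\ln k$ pairs of $U_L \times U_R$ are non-adjacent.

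Set $D=1536\sqrt{k}\ln k$. At most $k/512$ vertices of $U_L$ have more than $D$ non-neighbours in $U_R$. At least $k/512 \geq t$ vertices remain, so we can choose distinct $x_1,\ldots,x_t \in U_L$, each with at most $D$ non-neighbours in $U_R$.

We now choose disjoint sets $T_1,\ldots,T_t \subseteq U_R$ in turn, each of size at most three, so that $T_\ell$ consists of neighbours of $x_\ell$ and each of $x_1,\ldots,x_t$ has a neighbour in $T_\ell$. Suppose that $T_1,\ldots,T_{\ell-1}$ have been chosen, and let $A$ be the set of neighbours of $x_\ell$ outside these sets. For large $k$,
$$|A| \geq \frac{k}{256}-D-3t \geq \frac{k}{500}.$$
Pick three elements of $A$ independently and uniformly at random. The probability that one of $x_1,\ldots,x_t$ is adjacent to none of them is at most
$$t\left(\frac{500D}{k}\right)^3 = O\!\left(\frac{(\ln k)^3}{\sqrt{k}}\right),$$
which is less than $1$ for large $k$. So a suitable $T_\ell$ exists.

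The sets $S_\ell=\{x_\ell\} \cup T_\ell$ are disjoint, each induces a star, and every two are joined by an edge.
\end{proof}

Fix branch sets $S_1,\ldots,S_t$ of a $K_t$-minor of $Q$. Every choice so far depends only on $H$, and can be made by exhaustive search.

Now let $G$ be any graph with at least one vertex. We say that a pair $(a,a')$ of vertices of $G$ \emph{violates} an edge $ij$ of $Q$ if either
\begin{enumerate}
\item $i$ and $j$ lie in the same branch set, and $a \neq a'$; or
\item $i$ and $j$ lie in two different branch sets, and $aa' \notin E(G)$.
\end{enumerate}
The second case includes the possibility $a=a'$. The definition is symmetric in $a$ and $a'$, and an edge with an end outside the branch sets is never violated. A map $\alpha: U \to V(G)$ is \emph{valid} if there is no edge $ij$ of $Q$ that is violated by $(\alpha(i),\alpha(j))$.

The graph $G_H$ has vertex set $V \times V(G)$. For distinct vertices $(u,a)$ and $(v,a')$, we write $i=\varphi(u)$ and $j=\varphi(v)$, and set
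\begin{equation}
\label{host}
G_H\big((u,a),(v,a')\big) = \begin{cases}
\tau & \text{if } i=j,\\
1-H(u,v) & \text{if } ij \in E(Q) \text{ and } (a,a') \text{ violates } ij,\\
H(u,v) & \text{otherwise.}
\end{cases}
\end{equation}
In the last two cases $i \neq j$, so $u \neq v$ and $H(u,v)$ is defined.

\subsubsection{Analysis of the construction}
\label{analysis}

We relate valid maps first to cliques in $G$, and then to induced copies of $H$ in $G_H$.

\begin{lma}
\label{valid-clique}
A valid map exists if and only if $G$ contains $K_t$.
\end{lma}
\begin{proof}
If $a_1,\ldots,a_t$ form a clique, send every element of $S_\ell$ to $a_\ell$, and send the other elements of $U$ anywhere. This map is valid.

Conversely, a valid map is constant on each branch set, because the branch sets are connected. Any two branch sets are joined by an edge, so their values are adjacent in $G$, and in particular distinct. The $t$ values form a clique.
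\end{proof}

\begin{lma}
\label{complete}
If a valid map exists, then $H$ has a strong embedding in $G_H$.
\end{lma}
\begin{proof}
Let $\alpha$ be valid, and put $\theta(u)=(u,\alpha(\varphi(u)))$. This map is injective. Let $u,v \in V$ be distinct. If $\varphi(u)=\varphi(v)$, then $G_H(\theta(u),\theta(v))=\tau=H(u,v)$ by Condition 1. Otherwise, the validity of $\alpha$ excludes the second case of \eqref{host}, and again $G_H(\theta(u),\theta(v))=H(u,v)$.
\end{proof}

Both extremal choices are used in the converse.

\begin{lma}
\label{sound}
If $H$ has a strong embedding in $G_H$, then a valid map exists.
\end{lma}
\begin{proof}
Let $\theta$ be a strong embedding. For $x \in V$, write $\theta(x)=(u_x,a_x)$ and put $\psi(x)=\varphi(u_x)$. For distinct $x,y \in V$, the value $H(x,y)$ equals $G_H(\theta(x),\theta(y))$, and so can be read from \eqref{host}.

\begin{lblclaim}
\label{claim-folding}
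The map $\psi$ is a folding with image $U$.
\end{lblclaim}
\begin{proof}[Proof of Claim \ref{claim-folding}]
Let $x,y \in V$ be distinct, and put $i=\psi(x)$ and $j=\psi(y)$. If $i=j$, then $H(x,y)=\tau$ by \eqref{host}. This is Condition 1.

Suppose next that $i$ and $j$ are distinct colours in the same group, or that $(i,j) \in Z$. In both cases $ij \notin E(Q)$, so $H(x,y)=H(u_x,u_y)$ by \eqref{host}. We have $\varphi(u_x)=i$ and $\varphi(u_y)=j$, so Condition 2 or Condition 3 for $\varphi$, respectively, gives $H(u_x,u_y)=B(i,j)$. Hence $\psi$ satisfies Conditions 2 and 3.

Finally, $\psi(V) \subseteq \varphi(V)=U$, and equality holds because no folding has a smaller image.
\renewcommand{\qedsymbol}{$\square$ (Claim \ref{claim-folding})}
\end{proof}

Let $\sigma$ be a transversal of $\psi$ of minimum cost. By the choice of $\varphi$,
\begin{equation}
\label{cost-upper}
\cost(\sigma)=\defect(\psi) \leq \defect(\varphi).
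\end{equation}
For $i \in U$, define $\rho(i)=u_{\sigma(i)}$ and $\alpha(i)=a_{\sigma(i)}$. Then $\varphi(\rho(i))=\psi(\sigma(i))=i$. So $\rho$ is a transversal of $\varphi$, and
\begin{equation}
\label{cost-lower}
\cost(\rho) \geq \defect(\varphi).
\end{equation}
Let $\nu$ be the number of edges $ij$ of $Q$ that are violated by $(\alpha(i),\alpha(j))$.

\begin{lblclaim}
\label{claim-cost}
We have $\cost(\sigma)=\cost(\rho)+\nu$.
\end{lblclaim}
\begin{proof}[Proof of Claim \ref{claim-cost}]
Consider a pair $(i,j) \in U_L \times U_R$, and recall that $\theta(\sigma(i))=(\rho(i),\alpha(i))$ and $\theta(\sigma(j))=(\rho(j),\alpha(j))$.

If $ij$ is not a violated edge of $Q$, then \eqref{host} gives $H(\sigma(i),\sigma(j))=H(\rho(i),\rho(j))$. The pair therefore contributes equally to the two costs.

If $ij$ is a violated edge, then $(i,j) \notin M(\varphi)$ by the definition of $Q$, so $H(\rho(i),\rho(j))=B(i,j)$. By \eqref{host}, we then have $H(\sigma(i),\sigma(j))=1-B(i,j)$. The pair contributes $1$ to $\cost(\sigma)$ and $0$ to $\cost(\rho)$.
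\renewcommand{\qedsymbol}{$\square$ (Claim \ref{claim-cost})}
\end{proof}

Claim \ref{claim-cost}, together with \eqref{cost-upper} and \eqref{cost-lower}, gives
$$\defect(\varphi)+\nu \leq \cost(\sigma) \leq \defect(\varphi).$$
Thus $\nu=0$, and $\alpha$ is valid.
\end{proof}

\subsection{Complexity results}
\label{complexity-results}

\subsubsection*{The reduction}

We can now state the main result.

\begin{thm}
\label{main}
There is an absolute constant $k_0$ for which the following holds. For every graph $H$ on $k \geq k_0$ vertices, there is a projection taking each $n$-vertex graph $G$ to a graph $G_H$ on $kn$ vertices, such that $G_H$ contains an induced copy of $H$ if and only if $G$ contains a clique on $\lfloor k/2000 \rfloor$ vertices. After a computation that depends only on $H$, the graph $G_H$ can be constructed in time $O(k^2n^2)$.
\end{thm}
\begin{proof}
Let $G_H$ be the graph defined in Section \ref{construction}. The equivalence follows from Lemmas \ref{valid-clique}, \ref{complete} and \ref{sound}. None of the lower bounds on $k$ used above depends on $H$.

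By \eqref{host}, the adjacency of $(u,a)$ and $(v,a')$ is either independent of the edges of $G$, or equal to $G(a,a')$, or equal to $1-G(a,a')$. So the transformation is a projection. Once $\tau$, $\varphi$, $Q$ and the branch sets are known, each entry takes constant time to compute.
\end{proof}

\subsubsection*{Running times}

The first consequence is that the shape of a pattern affects its exponent by at most a constant factor.

\begin{cor}
\label{exponents}
For every sufficiently large $k$ and every $k$-vertex graph $H$,
$$\frac{e(K_k)}{2001} \leq e(H) \leq e(K_k).$$
\end{cor}
\begin{proof}
Theorem \ref{main} gives $e(K_t) \leq e(H)$, where $t=\lfloor k/2000 \rfloor$. If $t \geq 1999$, then $k \leq 2000t+1999 \leq 2001t$, so $\lceil k/t \rceil \leq 2001$. Both inequalities now follow from Proposition \ref{upper}.
\end{proof}

\begin{cor}
\label{eth}
Assume ETH. There is $\beta>0$ such that, for every sufficiently large $k$ and every $k$-vertex graph $H$, the problem $\Ind(H)$ cannot be solved in time $O(n^{\beta k})$. Consequently, there is no infinite class of pairwise non-isomorphic patterns on which induced subgraph detection can be solved in time $f(k)n^{o(k)}$, for any function $f$.
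\end{cor}
\begin{proof}
By Corollary \ref{exponents} and Proposition \ref{clique-eth}, we have $e(H) \geq \gamma k/2001$. For large $k$ this exceeds both $2$ and $\beta k$, where $\beta=\gamma/2002$. This proves the first statement.

An infinite class contains patterns of arbitrarily large order. An algorithm with running time $f(k)n^{o(k)}$, restricted to one sufficiently large pattern, would contradict the first statement.
\end{proof}

\subsubsection*{Bounded-depth circuits}

Because the reduction is a projection, it also transfers circuit lower bounds.

\begin{cor}
\label{circuits}
For every sufficiently large $k$ and every $k$-vertex graph $H$, the problem $\Ind(H)$ has no family of bounded-depth circuits of size $O(n^{\lfloor k/2000 \rfloor/4})$.
\end{cor}
\begin{proof}
Suppose that such a family exists. In its circuit for graphs on $kn$ vertices, replace each input by the constant or literal prescribed by Theorem \ref{main}. As $k$ is fixed, we obtain bounded-depth circuits of size $O(n^{t/4})$ for detecting $K_t$ in $n$-vertex graphs. This contradicts Theorem \ref{rossman}.
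\end{proof}

\section{Future directions}
\label{future}

Theorem \ref{main} determines the order of growth of the largest clique that every pattern can simulate, but the constant is small and the threshold $k_0$ is very large. Most of the loss in the constant comes from the eight halvings in Lemma \ref{stuck}. For paths and cycles, cliques of order $3k/4-O(1)$ can be simulated \cite{dv22}, so there is considerable room between the general bound and what is known in special cases.

\begin{question}
What is the supremum of the constants $c$ such that $e(H) \geq e(K_{\lfloor ck \rfloor})$ for every sufficiently large $k$ and every $k$-vertex graph $H$?
\end{question}

A second direction is to search for any one of several patterns, as in the uncoloured decision problems of \cite{meeks16}. Our theorem does not extend to all such problems: by Ramsey's theorem, every large graph contains either a clique or an independent set on $k$ vertices. The step of our proof that fails for this pair is Lemma \ref{stuck}, since one pattern collapses when $\tau=0$ and the other when $\tau=1$.

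\begin{question}
For which pairs of $k$-vertex graphs is it as hard to detect an induced copy of at least one of them as it is to detect a clique on $\Omega(k)$ vertices?
\end{question}

Finally, the choice between two kinds of colour class is not available for every type of structure. When both pattern and host are tournaments, a large colour class always contains a large transitive subtournament, and transitive patterns are themselves easy to detect. It would be interesting to know which parameter of a tournament determines its exponent up to a constant factor.

\end{document}
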